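# The asymptotic number of curve types on a closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula, with explicit constant, for the number of mapping class group orbits of closed curves with at most $K$ self-intersections on a closed surface. Its logarithmic form is a conjecture of Aougab and Souto. We also show that a random orbit converges to a random hyperbolic surface, and we identify the law of that surface. The proof rests on an exact count of non-simple multicurves on a train track and on a sharp entropy inequality for geodesic currents.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$ and Euler characteristic $\chi$. A *curve* is a nontrivial, primitive, unoriented free homotopy class. A *multicurve* is a finite sum of curves; repetitions and intersections are allowed. If $\iota$ is Bonahon's intersection form, then $i(\gamma)=\frac12\iota(\gamma,\gamma)$ is the minimal number of double points of $\gamma$. A *type* is an orbit of the orientation-preserving mapping class group $\mathrm{Mod}$.

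Let $\mathcal O(K)$ be the number of types of curves with $i\le K$, and let $\mathcal O^{\rm multi}(K)$ be the number of types of filling multicurves with $i\le K$.

### Previous results

Improving bounds of Sapir [Sa], Aougab and Souto [AS] proved
$$\pi\sqrt{2|\chi|}-o(1)\le \frac{\log\mathcal O(K)}{\sqrt K}\le4\sqrt{2|\chi|}+o(1),$$
and conjectured that the lower bound is sharp. They write the lower bound and the conjecture with the constant $\pi\sqrt{|\chi|}$. That is the value for the condition $\iota(\gamma,\gamma)\le K$, which counts each double point twice.

Torkaman [To] bounded the entropy of an ergodic current in terms of its self-intersection number, with a logarithmic loss. Parlier [Pa] used an encoding by partitions to bound the number of closed geodesics with $i\le K$ and length at most $T$ by a polynomial in $T$ times $e^{2\pi\sqrt{(|\chi|+1)K}}$. To my knowledge the conjecture has remained open.

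### New results

For a hyperbolic surface $X$, let $Z_X(s)=\prod_\beta\prod_{k\ge0}(1-e^{-(s+k)\ell_X(\beta)})$ be the Selberg zeta function, where $\beta$ runs over oriented primitive closed geodesics. Put
$$\rho(X)=\sqrt{Z_X'(1)/Z_X(2)}.$$
Let $\mathcal L_X$ be the Liouville current, and let $dX=\prod d\ell_j\,d\tau_j$ be Weil–Petersson volume. Integrals over moduli space $\mathcal M_g$ are orbifold integrals, so they include a factor $\frac12$ when $g=2$.

**Theorem 1.** *Put $L=\pi\sqrt{2|\chi|K}$ and $c_g=2^{3-2g}\big(4\pi^3(g-1)\big)^{3-3g}$. As $K\to\infty$,*
$$\mathcal O(K)\sim\frac{c_g}{2\sqrt2}\Big(\int_{\mathcal M_g}\rho(X)\,dX\Big)\,L^{3g-4}e^{L},$$
$$\mathcal O^{\rm multi}(K)\sim\frac{c_g}{\sqrt{2\pi}}\,\mathrm{Vol}(\mathcal M_g)\,L^{3g-7/2}e^{L}.$$
*In either count, let $\gamma$ be a uniformly random type. Then $\pi^2|\chi|\gamma/L$ converges in law, modulo $\mathrm{Mod}$, to $\mathcal L_X$. The law of $X$ is proportional to $\rho(X)\,dX$ for curves and to $dX$ for multicurves.*

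The next theorem concerns the entropy $h(\mu)$ of a geodesic current, defined in §2.

**Theorem 2.** *Every geodesic current $\mu$ satisfies*
$$h(\mu)^2\le\pi^2|\chi|\,\iota(\mu,\mu).$$
*Equality holds exactly for measured laminations and for multiples of Liouville currents of hyperbolic metrics.*

For the Liouville current of a negatively curved metric, this is Katok's inequality for metric entropy [Ka]. Theorem 2 answers Torkaman's question about non-ergodic currents. For closed surfaces it also answers Parlier's question about growth rates (Corollary 5).

**Theorem 3.** *Let $\tau\subset S$ be a trivalent train track with nonnegative integer weights $w$ satisfying the switch conditions. Let $a_v,b_v$ be the two weights that merge at the switch $v$. Summing over all multicurves, simple or not, carried by $\tau$ with weights $w$,*
$$\sum_\gamma q^{i(\gamma)}=\prod_v\binom{a_v+b_v}{a_v}_q^{1/2}.$$

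For large weights on a maximal track, the right side tends to $\prod_{n\ge1}(1-q^n)^{-(6g-6)}$. The coefficients of $q$ and $q^2$ agree with the constants found by Erlandsson and Souto [ES] for one and two self-intersections. The idea of resolving crossings to obtain a simple multicurve, used in §5, also comes from [ES].

**Outline.** Theorem 3 (§3) gives a map from multicurves to simple multicurves whose fibres are counted by coloured partitions. Theorem 2 (§4) shows that a typical element of a fibre is close to a Liouville current (§5). In §§6–7 we find the proportion of a fibre that is connected. In §8 we sum over fibres.

## 2. Conventions and standard facts

Throughout,
$$d=6g-6,\qquad A=\pi^2|\chi|,\qquad t=\sqrt{A/(2K)},$$
so that $L=A/t$. The letter $C$ denotes a constant that may change from line to line.

**Partitions.** Write $\prod_{n\geq 1}(1-q^n)^{-d}=\sum p(k)q^k$ and $P(K)=\sum_{k\le K}p(k)$. Meinardus' theorem [An, Ch. 6] gives
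$$p(K)/t\sim P(K)\sim(t/2\pi)^{d/2}(2\pi L)^{-1/2}e^{L}.\tag{1}$$
It follows that $p(k)\le Ce^{t(k-K)}p(K)$ for all $k$, and that $p(k)\sim e^{t(k-K)}p(K)$ when $t(k-K)$ is bounded.

**Currents** [B1, EM]. The form $\iota$ is continuous. The map $X\mapsto\mathcal L_X$ is a proper embedding of Teichmüller space $\mathcal T$, with $\iota(\mathcal L_X,\cdot)=\ell_X$ and $\iota(\mathcal L_X,\mathcal L_X)=A$. A current $\nu$ is *filling* if $\iota(\nu,\mu)>0$ for all $\mu\neq0$; the function $\iota(\nu,\cdot)$ is then proper. Filling currents form an open set, on which $\mathrm{Mod}$ acts properly discontinuously.

For disjoint arcs $I,J$ at infinity, $\mu(I\times J)$ is the mass of the geodesics joining them. Bonahon [B1, Thm. 13] proved that $\mu$ equals some $\mathcal L_X$ if and only if
$$e^{-\mu([a,\xi]\times[b,c])}+e^{-\mu([\xi,b]\times[c,a])}=1\tag{2}$$
for all cyclically ordered $a,\xi,b,c$.

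**Entropy.** A current $\mu$ defines a measure $\hat\mu$ on $T^1X$ of mass $\ell_X(\mu)$, invariant under the geodesic flow and the flip. Put
$$h(\mu)=\ell_X(\mu)\,h_{KS}\big(\hat\mu/\ell_X(\mu)\big).$$
By Abramov's formula, $h$ does not depend on $X$. It is additive, homogeneous and upper semicontinuous. Also $h\le\ell_X$, with equality exactly on the multiples of $\mathcal L_X$.

We need a large deviation bound in the style of Kifer [Ki].

**Lemma 4.** *Let $Q$ be a compact set of currents and let $\eta>0$. There is a neighbourhood $U$ of $Q$ such that, for all $t>0$, at most $Ce^{(\max_Qh+\eta)/t}$ multicurves $\gamma$ have $t\gamma\in U$.*

*Proof.* By compactness we may assume $Q=\{\mu\}$. The dual variational principle [Wa, Thm. 9.12] gives a continuous function $f$ on $T^1X$ such that $-f$ has negative pressure and $f(\mu):=\int f\,d\hat\mu<h(\mu)+\eta$. Since pressure is convex, we may take $f$ flip-invariant.

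Then $f(\beta)>0$ for every curve $\beta$, and $\sum_\beta e^{-f(\beta)}<\infty$. Hence $\sum_\gamma e^{-f(\gamma)}=\prod_\beta(1-e^{-f(\beta)})^{-1}<\infty$. Take $U=\{\nu:f(\nu)<h(\mu)+\eta\}$. ∎

Given a neighbourhood $U$ of $\mathcal L_X$, call a nonzero multicurve $\beta$ *$U$-atypical* if $A\beta/\ell_X(\beta)\notin U$. By Lemma 4, there is $c>0$ such that
$$\#\{\beta\ U\text{-atypical}:\ \ell_X(\beta)\le T\}\le Ce^{(1-c)T}.\tag{3}$$

**Train tracks** [PH]. A curve is carried by a train track in at most one way. In the universal cover, train paths are embedded quasigeodesics, any two meet in a connected set, and diverging paths have distinct endpoints. Each system of integer weights is realised by exactly one simple multicurve.

## 3. Proof of Theorem 3

An *abstract track* is a finite trivalent graph, possibly with circle components. At each switch one half-branch is *large* and the other two are *small*. The small ones are labelled left and right, as seen from the large one. A branch is *large* if both its ends are large. A multicurve on the track is a sum of primitive closed unoriented train paths.

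A *crossing* of a multicurve is a pair of strands that run together along a finite path and separate at both its ends, with the same strand leaving to the left at both ends. Let $\mathrm{cr}$ be the number of crossings.

For a track in $S$ we have $\mathrm{cr}=i$, because two lifts have linked endpoints exactly when they exchange sides along their common segment. For the same reason, $\mathrm{cr}$ on an abstract track is the self-intersection number in the oriented ribbon surface obtained by thickening the track.

We prove the formula for $\mathrm{cr}$ on all abstract tracks, for $0<q<1$, by induction on $\sum_v(a_v+b_v)^2$. Branches of weight zero are always erased, which changes neither side. If there are no switches, both sides equal $1$.

Otherwise, in a component with switches, take a branch of maximal weight $n$. It is large. Let $a,b$ be the left and right small weights at one end, and $a',b'$ those at the other.

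*Split* this branch: replace it by four branches, one joining each small half-branch at one end to each small half-branch at the other. The four old small half-branches become the large sides of four new switches. At each new switch, label an exit left or right according to the old label of the half-branch to which it leads. Closed train paths before and after splitting correspond bijectively.

Let $x$ be the weight of the new left–left branch and $y$ that of the right–right branch. The other two weights are $a-x$ and $b-y$, and $y-x=b'-a$. Every crossing persists, except those whose common path is exactly the split branch. There are $xy$ of these, so
$$\mathrm{cr}_{\rm old}=\mathrm{cr}_{\rm new}+xy.\tag{4}$$

The induction parameter drops, since $a^2+b^2+a'^2+b'^2<2n^2$. The ratio of the new product to the old one is
$$\left[\frac{\binom ax_q\binom by_q\binom{a'}x_q\binom{b'}y_q}{\binom na_q\binom n{b'}_q}\right]^{1/2}=\frac{\binom ax_q\binom by_q}{\binom n{b'}_q}.$$
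The inductive step is therefore the $q$-Vandermonde identity
$$\sum_{y-x=b'-a}q^{xy}\binom ax_q\binom by_q=\binom n{b'}_q.\qquad∎$$

## 4. Proof of Theorem 2

We prove an inequality for each ideal triangle and then average over all triangles, in the spirit of Gromov–Thurston smearing. Fix $X=\Gamma\backslash\mathbb H^2$. Suppose first that $\mu$ has no atoms. By Poincaré recurrence, the geodesics with any given endpoint then have measure zero.

**Step 1: one triangle.** Let $\Delta=(a,b,c)$ be a counterclockwise triple at infinity. On the arc $(a,b)$ define measures
$$\nu_1(E)=\mu(E\times(b,c)),\qquad\nu_2(E)=\mu(E\times(c,a)).$$
Put $\nu=\nu_1+\nu_2$ and $r=d\nu_1/d\nu$. The functions $x(\xi)=\nu_1((a,\xi))$ and $y(\xi)=\nu_2((\xi,b))$ are finite and continuous. Define
$$I(\Delta)=\int y\,d\nu_1,\qquad H(\Delta)=-\int\big(r\log r+(1-r)\log(1-r)\big)\,d\nu.$$

The function $s=x-y$ pushes $\nu$ forward to Lebesgue measure on an interval. Gibbs' inequality, comparing $r$ with $1/(1+e^{-s})$, gives
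$$\begin{aligned}H(\Delta)&\le\int\log(1+e^{-s})\,d\nu_1+\int\log(1+e^{s})\,d\nu_2\\
&=\int\log(1+e^{-|s|})\,d\nu+\int(y-x)^+d\nu_1+\int(x-y)^+d\nu_2.\end{aligned}$$
The first term is at most $\int_{\mathbb R}\log(1+e^{-|s|})\,ds=\pi^2/6$. The region under the monotone curve $\xi\mapsto(x,y)$ has area $I(\Delta)$, and the other two terms are the areas of its parts above and below the diagonal. Hence
$$H(\Delta)\le I(\Delta)+\pi^2/6.\tag{5}$$

If equality holds with $I(\Delta)<\infty$, then $s$ has range $\mathbb R$ and $r=1/(1+e^{-s})$ almost everywhere. Integrating gives $x=\log(1+e^s)$ and $y=\log(1+e^{-s})$, so
$$e^{-x}+e^{-y}=1.$$
This is Vershik's limit shape for partitions [Ve]. It is also exactly Bonahon's relation (2).

**Step 2: averaging $I$.** Identify the space $\Theta$ of counterclockwise triples with $\mathrm{PSL}_2\mathbb R$. Normalise Haar measure $m$ so that $\mathrm{PSL}_2\mathbb Z$ has covolume one. Then
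$$m(\Gamma\backslash\Theta)=\frac{2\pi|\chi|}{\pi/3}=6|\chi|.$$
Translate the Farey tessellation by a random element of $\mathrm{PSL}_2\mathbb R/\mathrm{PSL}_2\mathbb Z$. Each tile gives three triples, and the expected number of these triples in a set $E\subset\Theta$ is $m(E)$.

The quantity $I(\Delta)$ is the mass of unordered pairs of crossing geodesics that enter $\Delta$ through the side $ab$ and leave through different sides. Two given crossing geodesics almost surely share a nontrivial finite segment of the dual tree of the tessellation. So they are counted by exactly two triples, one at each end of that segment. Unordered crossing pairs have mass $\iota(\mu,\mu)/2$ modulo $\Gamma$. By Fubini,
$$\int_{\Gamma\backslash\Theta}I\,dm=\iota(\mu,\mu).\tag{6}$$

**Step 3: averaging $H$.** Regard $\mu$ as a symmetric measure on ordered pairs $(\xi,\eta)$, so that $\hat\mu=\frac12\mu\times\text{arclength}$. Disintegrating over the backward endpoint $\xi$ gives measures $\mu_\xi$ on the forward endpoints, defined up to scale. These are the conditional measures of $\hat\mu$ on unstable horocycles.

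If the geodesic $(\xi,\eta)$ enters $\Delta$ through $ab$, put
$$j=\log\frac{\mu_\xi((b,a))}{\mu_\xi(J)}\ge0,$$
where $J$ is whichever of $(b,c)$ and $(c,a)$ contains $\eta$. Then $H(\Delta)=\int j\,d\mu$.

For a unit vector $v$, let $\Sigma_T(v)$ be the sum of $j$ over the tiles that its geodesic enters during $[0,T]$. By Fubini,
$$\int_{T^1X}\mathbb E\,\Sigma_T\,d\hat\mu=\frac T2\int_{\Gamma\backslash\Theta}H\,dm.$$
The sum telescopes to $\log\mu_\xi(J_0)-\log\mu_\xi(J_T)$, where $J_T\ni\eta$ is the arc cut off by the first edge crossed after time $T$.

Use upper half-plane coordinates with $\xi=\infty$, $\eta=0$ and $v$ at height one. The law of the bounded interval $e^TJ_T$ does not depend on $T$. So for each $\epsilon>0$, we have $J_T\subset[-e^{-(1-\epsilon)T},e^{-(1-\epsilon)T}]$ with probability tending to one.

By the Ledrappier–Young formula [LY], for almost every $v$ the quantity $-\frac1T\log\mu_\xi([-e^{-T},e^{-T}])$ tends to the entropy of the ergodic component of $v$. Fatou's lemma now gives
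$$2h(\mu)\le\int_{\Gamma\backslash\Theta}H\,dm.\tag{7}$$

**Conclusion.** By (5)–(7), $2h(\mu)\le\iota(\mu,\mu)+A$. Applying this to all multiples of $\mu$ gives $h(\mu)^2\le A\,\iota(\mu,\mu)$.

If equality holds and $\iota(\mu,\mu)>0$, rescale so that $h(\mu)=\iota(\mu,\mu)=A$. Then (5) is an equality for almost every $\Delta$. By continuity (2) holds for all quadruples, so $\mu$ is a Liouville current.

For general $\mu$, the atomic part is carried by closed geodesics and has entropy zero. Removing it does not increase $\iota(\mu,\mu)$. If the atomic part is nonzero and the remainder is filling, removing it strictly decreases $\iota(\mu,\mu)$. The inequality and the equality statement follow, since the currents with $\iota(\mu,\mu)=0$ are the measured laminations. ∎

**Corollary 5.** *On a closed hyperbolic surface, the number of multicurves of length at most $T$ with $i\le\varepsilon T^2$ has exponential growth rate $\min\{1,\pi\sqrt{2|\chi|\varepsilon}\}$.*

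*Proof.* The upper bound follows from Lemma 4 and Theorem 2. For the lower bound, (3) and Huber's theorem show that $e^{(c-o(1))T}$ curves of length at most $cT$ have $i\le(c^2+o(1))T^2/(2A)$. ∎

## 5. Resolving crossings

Fix a pseudo-Anosov class $\phi$ whose invariant laminations have only triangular complementary regions [MS]. Let $\lambda^+$ be its attracting lamination and $\lambda$ its repelling lamination.

After replacing $\phi$ by a power, there is a maximal trivalent track $\tau$ that carries $\phi(\tau)$, carries $\lambda^+$ with positive weights, and meets $\lambda$ efficiently [PP, PH]. It has $2d$ switches. Efficiency gives numbers $\lambda_e\ge0$ with
$$\iota(\gamma,\lambda)=\sum_e\lambda_e\,w_e(\gamma)\tag{8}$$
for every carried multicurve $\gamma$. The tracks $\phi^{-n}\tau$ have the same properties.

For any multicurve $\gamma$, the track $\tau$ carries $\phi^n\gamma$ for large $n$. Indeed $\iota(\phi^n\gamma,\lambda^+)\to0$, so no geodesic in a Hausdorff limit of $\phi^n\gamma$ crosses $\lambda^+$. By maximality, all such geodesics are leaves of $\lambda^+$.

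Define $\Pi(\gamma)$ to be the simple multicurve with the same weights as $\gamma$ on $\phi^{-n}\tau$. This does not depend on large $n$, because carrying maps act linearly on weights.

**Proposition 6.**

1. *For every simple multicurve $\sigma\ne0$, the fibre $\Pi^{-1}(\sigma)$ has exactly $p(k)$ elements with $i=k$.*
2. *For every current $\mu$ we have $\iota(\Pi\gamma,\mu)\le\iota(\gamma,\mu)$, with equality for $\mu=\lambda$.*

*Proof.* The fibre is the increasing union, over $n$, of its elements carried by $\phi^{-n}\tau$. All weights of $\sigma$ on that track tend to infinity. So each of the $2d$ binomials in Theorem 3 tends coefficientwise to $\prod_m(1-q^m)^{-1}$. This proves part 1.

If $\gamma$ has a crossing, exchange the two strands at a point of their common path. This keeps the weights and smooths an essential crossing. Such a smoothing strictly decreases hyperbolic length and does not increase the intersection number with any current [MT]. Repeating it, we reach $\Pi\gamma$. Equality for $\lambda$ follows from (8). ∎

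We use three known facts about Thurston's horocyclic foliation $F(X)\in\mathcal{ML}$ associated with $\lambda$.

- **(F1)** The map $F$ is a homeomorphism from $\mathcal T$ onto $\Omega=\{\sigma\in\mathcal{ML}:\iota(\sigma,\lambda)>0\}$ [Th, §9]. It carries $dX$ to the symplectic Thurston volume [SB, Mi]. That volume is $2^{2g-3}$ times the measure $\lim_{t\to0}t^d\sum_\sigma\delta_{t\sigma}$, where $\sigma$ runs over simple multicurves [MoT].
- **(F2)** On $\mathcal{ML}$ we have $\iota(F(X),\cdot)\le\ell_X$, with equality at $\lambda$. Indeed, the transverse measure of $F(X)$ is at most arclength, and equals arclength along $\lambda$.
- **(F3)** In train track coordinates, $\ell_X$ has a linear derivative at $\lambda$, and this derivative determines $X$ [Th, Thm. 7.1 and §9; B2].

They imply that
$$\text{if }\iota(F(X),\cdot)\le\ell_Y\text{ with equality at }\lambda,\text{ then }Y=X.\tag{9}$$
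Indeed, $\iota(F(X),\cdot)$ is convex in train track coordinates. Any subgradient of it at $\lambda$ must equal the derivatives of both $\ell_X$ and $\ell_Y$.

**Proposition 7.** *Suppose $t\to0$ and $t\sigma_t\to F(X)$, where the $\sigma_t$ are simple multicurves. For every open $U\ni\mathcal L_X$ there is $c>0$ such that, for small $t$,*
$$\#\{\gamma\in\Pi^{-1}(\sigma_t):\ i(\gamma)\le(1+c)K,\ t\gamma\notin U\}\le e^{(A-c)/t}.$$

*Proof.* A current $\mu$ with $\iota(\mu,\lambda)=0$ is a multiple of $\lambda$, so $F(X)+\lambda$ is filling. By Proposition 6,
$$\iota(t\gamma,t\sigma_t+\lambda)\le\iota(t\gamma,t\gamma)+\iota(t\sigma_t,\lambda),$$
and the right side is bounded. Hence the currents $t\gamma$ stay in a compact set. As $c,t\to0$, they accumulate only on the compact set
$$Q=\{\mu:\ \iota(\mu,\mu)\le A,\ \ \iota(F(X),\cdot)\le\iota(\mu,\cdot)\text{ with equality at }\lambda\}.$$
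By Theorem 2 and (9), $h<A$ on $Q\setminus U$. Apply Lemma 4 to $Q\setminus U$. ∎

## 6. Gluing arcs into loops

### 6.1 Uniform gluings

Consider $N$ arcs whose $2N$ ends carry signs, $N$ of each sign. The numbers of $++$ arcs and of $--$ arcs are equal; call this number $a$. The other arcs are *mixed*. A *gluing* is a bijection from the $-$ ends to the $+$ ends. It assembles the arcs into loops.

Suppose that $M$ arcs are marked. Let $E$ be the event that every loop contains a marked arc, and let $G$ be its probability under a uniform gluing.

**Lemma 8.**

1. *If $M=1$, then $G=(\sqrt{\pi a}+O(1))/N$.*
2. *Uniformly as $N\to\infty$, we have $G=2\sqrt{aM}/N+O(M/N)+o(1)$.*
3. *If $N\ge2$, then for every $-$ end $x$ and every $+$ end $y$, we have $\mathbb P(E\mid x\text{ is glued to }y)\le\frac N{N-1}G$.*

*Proof.* An unmarked mixed arc closes on itself with probability $1/N$. Otherwise it is inserted into a junction of a uniform gluing of the other arcs. Therefore
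$$\text{deleting an unmarked mixed arc multiplies }G\text{ by }N/(N-1).\tag{10}$$

*Part 1.* Here $E$ says that there is only one loop, whichever arc is marked. If $a=0$, then $G=1/N$. Otherwise delete the mixed arcs. The $++$ arcs then induce a uniform perfect matching of the $2a$ negative ends. Thus
$$G=\frac{2a}N\prod_{j=1}^{a-1}\frac{2j}{2j+1},$$
and Wallis' formula applies.

*Part 2.* Since $G$ increases when marks are added, it suffices to treat the case where $M/N$ is bounded below. Let $m_+,m_-,m_0$ count the marked $++$, $--$ and mixed arcs. Put
$$W=\frac1N\begin{pmatrix}N-2a-m_0&2(a-m_+)\\2(a-m_-)&N-2a-m_0\end{pmatrix}.$$
Any $r$ prescribed compatible junctions occur with probability asymptotic to $N^{-r}$. By the method of moments, the numbers of unmarked loops with $r$ arcs are asymptotically independent Poisson variables with means $\mathrm{tr}(W^r)/(2r)$.

A given set of $r$ arcs forms a loop with probability at most $1/\binom Nr$. So the expected number of unmarked loops with $r$ arcs is at most $(1-M/N)^r$, which controls large $r$. Hence $G=\det(1-W)^{1/2}+o(1)$. Finally,
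$$N^2\det(1-W)=4aM+m_0^2-4m_+m_-.$$

*Part 3.* The event $E$ depends only on the partial pairing $\mathcal U$ of ends given by the unmarked arcs. Call the other ends *free*. We may assume $xy\notin\mathcal U$. Let $x',y'$ be the partners of $x,y$ in $\mathcal U$, when they exist.

Form $\mathcal U'$ by deleting $xx'$ and $yy'$, adding $xy$, and adding $x'y'$ if both partners exist. By (10), the claim is that $G(\mathcal U')\le G(\mathcal U)$. This is clear if $x$ and $y$ are both free. If $xx'$ or $yy'$ is mixed, the two pairings are isomorphic. By symmetry, the remaining case is that $xx'$ is a $--$ arc, while $y$ is free or $yy'$ is a $++$ arc.

Delete these arcs. We need only consider gluings in which the remaining unmarked arcs form no loop. Such a gluing links the free ends in pairs by paths; write $\sim$ for this relation. If $x,x',y,y'$ all exist and are linked among themselves, both pairings produce a loop, so exclude this case. Then:

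- $\mathcal U$ produces a loop exactly when $x\sim x'$ or $y\sim y'$;
- $\mathcal U'$ produces a loop exactly when one of the disjoint events $x\sim y$ and $x'\sim y'$ occurs.

Events involving a nonexistent $y'$ are empty.

Suppose $x\sim x'$. Follow the path from $x'$ through its first $++$ arc, and let $u$ be the far end of that arc. Exchange the ends to which $u$ and $y$ are glued. They lie on different paths, so no loop is created. Now $x\sim y$, and we are still outside the excluded case. The path from $x'$ to $u$ is unchanged, so this operation is injective.

In the same way, $\{y\sim y'\}$ injects into $\{x'\sim y'\}$. Thus $\mathcal U'$ produces a loop at least as often as $\mathcal U$. ∎

### 6.2 Weighted gluings

Let $\psi>0$ satisfy $|\log\psi(k+1)-\log\psi(k)|\le\theta$, with $\theta$ small. Among the multicurves with given weights on a track in $S$, choose $\gamma=\sum m_\beta\beta$ with probability proportional to $\psi(i(\gamma))$.

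Next choose independent uniform permutations of $m_\beta$ letters. Replace $m_\beta\beta$ by closed paths $\beta^r$, one for each cycle of length $r$. We call these closed paths the *loops* of $\gamma$. Given $\gamma$, a system of loops has probability $1/|\mathrm{Aut}|$, where automorphisms rotate powers and permute equal loops.

A *gate* is an interior point $z$ of a branch, with its two sides labelled $\pm$. Let $N$ be its weight. Cutting at $z$ leaves the *data* at $z$: a multiset of $N$ arcs, together with the loops that miss $z$. No train path equals its reverse. So, by the orbit–stabiliser theorem, the conditional law given the data is obtained by labelling the arcs and choosing a gluing with probability proportional to $\psi(i)$.

We *narrow* the gate as follows. Split large branches that do not contain $z$, by any fixed rule, until none remain. This terminates, as in §3. The weights in each splitting are determined by the data. So by (4), $i$ differs from $\mathrm{cr}$ on the new track by a constant that does not depend on the gluing. Every component with switches has a large branch, so there are now two cases.

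- If $z$ lies on a circle, all gluings give the same multicurve. The gluing is then uniform, and we stop.
- If $z$ lies on a large branch, move it across the switch on its $-$ side, into the heavier small half-branch. The new gate has weight in $[N/2,N)$.

Passing to the data at the new gate amounts to revealing how the $-$ ends from the lighter half-branch are glued. Every regluing at the new gate is a regluing at the old one. So, given all the data seen so far, the law is again a gluing weighted by $\psi(i)$, and we can repeat the procedure.

**Lemma 9.** *At any gate in this procedure with $\theta N\le1$, and for any marking of the arcs, the conditional probability of $E$ is $e^{O(\theta N)}G$.*

*Proof.* First we show that, at a gate of weight $n$, changing the gluing by a transposition changes $i$ by at most $3n$. Take a geodesic representative in the ribbon surface of the current track, using parallel copies for multiplicities. It has $\mathrm{cr}$ double points and meets the transversal at the gate $n$ times. Joining parallel copies to form the loops through the gate adds at most $n$ double points. Exchanging two strands at the transversal adds at most $2n$. This bounds the increase of $\mathrm{cr}$, and the decrease is bounded by symmetry.

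Now reveal the gluing one $-$ end at a time, in the order given by continued narrowing. When $k$ ends remain, either the current gate has weight at most $2k$ or the remaining gluing is uniform. Transpositions give bijections between the completions of the $k$ possible next choices. So each choice has conditional probability $(1+O(\theta k))/k$.

Let $G_k$ be the probability of $E$ if the remaining $k$ ends were glued uniformly. For $k\ge2$, Lemma 8(3) shows that
$$D=\tfrac k{k-1}G_k-G_{k-1}\ge0$$
for every next choice. The uniform mean of $D$ is $G_k/(k-1)$. Because $D\geq0$, its true mean is $(1+O(\theta k))G_k/(k-1)$. Therefore the true conditional mean of $G_{k-1}$ is $(1+O(\theta))G_k$. Iterate, using $G_N=G$ and $G_1=\mathbf 1_E$. ∎

## 7. The probability of being connected

**Proposition 10.** *Let $c(\sigma,K)$ be the number of curves in $\Pi^{-1}(\sigma)$ with $i\le K$.*

1. *Uniformly in $\sigma$, we have $c(\sigma,K)\le C\sqrt t\,P(K)$.*
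2. *If $t\to0$ and $t\sigma_t\to F(X)$, then $c(\sigma_t,K)\sim\frac12\sqrt{\pi t/A}\;\rho(X)\,P(K)$.*

*Proof.* Fix $B\ge2$ and $u\ge0$, and put
$$\psi_u(k)=\min\{1,e^{-B(t(k-K)+u)}\}.$$
Thus $\theta=Bt$. By Proposition 6 and (1), a fibre has total $\psi_u$-weight asymptotic to $\frac B{B-1}e^{-u}P(K)$. For each fixed $c>0$, the elements with $i>(1+c)K$ carry an exponentially small proportion of this weight.

Choose $n$ so large that $\phi^{-n}\tau$ carries every element of the fibre with $i\le2K$, and all weights exceed $1/t$. Use the random model of §6.2 on this track, starting from any gate $z_0$.

For part 1, take $B=2$ and $u=0$. Narrow the gate until $N\le1/\theta$ or a circle is reached. Then $N>1/(2\theta)$. By Lemmas 8(1) and 9, the probability of a single loop is $O(\sqrt t)$. This proves part 1.

For part 2 it suffices to prove, for all $B$ and $u$, that
$$\mathbb P(\text{one loop})\sim\tfrac12\sqrt{\pi t/A}\;\rho(X).\tag{11}$$
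Indeed, proper powers $\beta^r$ with $i\le2K$ are negligible: they have $r=O(1/t)$, $\Pi\beta=\sigma_t/r$ and $i(\beta)\le K/2$. The sharp cutoff then follows from
$$\psi_u-e^{-Bu}\psi_0\le\mathbf 1_{k\le K}\le\psi_0,$$
by letting $B\to\infty$ and then $u\to0$.

Write $\ell=\ell_X$ and $\lambda(\cdot)=\iota(\cdot,\lambda)$, and scale $\lambda$ so that $\ell(\lambda)=A$. Then $\lambda(\gamma)=\lambda(\sigma_t)\sim A/t$ on the whole fibre. By Proposition 7, there are neighbourhoods $U_t$ shrinking to $\mathcal L_X$ such that $\mathcal G=\{t\gamma\in U_t\}$ has probability at least $1-t^2$.

We prove (11) by placing random marks on the loops and computing, in two ways, the probability that every loop is marked.

**Step 1: short loops.** For a multicurve $\beta$, write $\gamma\ge\beta$ if $\gamma-\beta$ is a multicurve. Weights are additive, so subtracting $\beta$ maps the elements $\gamma\ge\beta$ of a fibre, if there are any, onto another fibre $\Pi^{-1}(\sigma_t')$.

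If $\beta$ is fixed, such elements exist for small $t$, and $t\sigma'_t\to F(X)$. To see this, use a fixed track $\phi^{-n}\tau$ that carries $\beta$ and carries $F(X)$ with positive weights. By Proposition 7, outside a set of negligible weight, adding $\beta$ back increases $t\,i$ by $\ell(\beta)+o(1)$. Hence
$$\mathbb P(\gamma\ge\beta)\to e^{-\ell(\beta)}.$$
So the multiplicities of the curves converge to independent geometric variables. Consequently, the numbers of loops $\beta^r$ converge to independent Poisson variables with means $e^{-r\ell(\beta)}/r$.

**Step 2: long loops.** Let $\eta>0$. There is $\delta>0$ such that, on $\mathcal G$ and for small $t$, every $\beta\le\gamma$ with $\ell(\beta)\le\delta/t$ satisfies
$$i(\gamma)-i(\gamma-\beta)=\iota(\gamma,\beta)-i(\beta)\ge(1-\eta)\ell(\beta)/t.$$
Here we used $i(\beta)\le C\ell(\beta)^2$. Summing over the fibre containing $\gamma-\beta$, and using the bound on $p(k)$ after (1), gives
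$$\mathbb P(\mathcal G,\ \gamma\ge\beta)\le Ce^{-(1-\eta)\ell(\beta)}\qquad\text{whenever }\ell(\beta)\le\delta/t.\tag{12}$$
A uniform permutation has at most one $r$-cycle on average. So (12) also bounds the expected number of copies of a given loop on $\mathcal G$.

On $\mathcal G$ there are $O(1/\delta)$ loops $\beta$ longer than $\delta/t$. For these, every limit of $t\beta$ is dominated by $\mathcal L_X$, and so is a multiple of $\mathcal L_X$ by ergodicity. Thus, for fixed $U$ and small $t$, none of them is $U$-atypical. Combining (3) with (12) for small $\eta$, we obtain
$$\lim_{T\to\infty}\limsup_{t\to0}\ \mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{\substack{U\text{-atypical loops }\beta\\ \ell(\beta)>T}}\ell(\beta)\Big]=0.\tag{13}$$

**Step 3: marks.** Fix $s>0$. Using (8), give each traversal of a branch $e$ an independent Poisson number of marks with mean $s\lambda_e$. A loop $\beta$ is then unmarked with probability $e^{-s\lambda(\beta)}$. Let $E_s$ be the event that every loop is marked.

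Choose $U$ so that loops which are not $U$-atypical have $\lambda\ge\ell/2$. Step 2, with $\eta<s/2$, shows that the probability of an unmarked loop longer than $T$ tends to zero as $t\to0$ and then $T\to\infty$. So Step 1 gives
$$\lim_{t\to0}\mathbb P(E_s)=\prod_{\text{curves }\beta}\big(1-e^{-\ell(\beta)-s\lambda(\beta)}\big).$$

For any $\eta>0$, the curves with $|\lambda/\ell-1|>\eta$ have $\sum e^{-\ell}<\infty$, by (3). As $s\to0$, the product therefore lies, up to factors $1+o(1)$, between the two products with $\lambda$ replaced by $(1\pm\eta)\ell$. Also
$$\prod_{\text{curves }\beta}\big(1-e^{-(1+s)\ell(\beta)}\big)=\big(Z_X(1+s)/Z_X(2+s)\big)^{1/2},$$
and $Z_X$ has a simple zero at $1$. Hence
$$\lim_{s\to0}\lim_{t\to0}\mathbb P(E_s)/\sqrt s=\rho(X).\tag{14}$$

**Step 4: a small gate.** Fix a small $\epsilon>0$, and narrow the gate until $N\le\epsilon/t$ or a circle is reached. In either case $N>\epsilon/(2t)$. Stopping at a circle with $N>\epsilon/t$ would give $t\gamma$ an atom of mass greater than $\epsilon$. This is impossible on $\mathcal G$ for small $t$, so we discard this event, whose probability is at most $t^2$.

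*Claim.* There are $U$ and $T_0$, depending on $\epsilon$ and $X$, with the following property. On $\mathcal G$ and for small $t$, every loop that passes the gate at most twice is $U$-atypical or has length at most $T_0$.

To prove this, lift $z_0$ to $\tilde z_0$ in the universal cover. Passages through the final gate correspond to certain lifts of $\gamma$ through $\tilde z_0$. Splitting preserves the left–right order of rays. Each move of the gate selects an initial or final segment in the order of the negative rays. So the selected lifts are those through $\tilde z_0$ whose negative endpoint lies in a certain interval.

Let $I$ and $J$ be the disjoint closed arcs spanned by their negative and positive endpoints. Joining the extreme rays at $\tilde z_0$ gives two train lines. A train line with endpoints in the interiors of $I$ and $J$ cannot cross either of them, so it passes through $\tilde z_0$. Thus $t\gamma(I\times J)>\epsilon/2$, and a loop $\beta$ passes the gate at least $\beta(\mathring I\times\mathring J)$ times.

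Boxes of Liouville measure $\epsilon/4$ form a compact family modulo $\Gamma$, and their boundaries are null. So every current in a small neighbourhood $U$ of $\mathcal L_X$ gives each such box, open or closed, mass between $\epsilon/8$ and $\epsilon/2$. On $\mathcal G$, it follows that $I\times J$ is not contained in such a box, and hence contains one. A loop that is not $U$-atypical therefore passes the gate at least $\epsilon\ell(\beta)/(8A)$ times. This proves the claim.

The claim has two consequences. First, by (12) and (13), the loops that miss the gate have bounded expected total length on $\mathcal G$. Hence
$$\limsup_{t\to0}\mathbb P(\text{some loop missing the gate is marked})=O_\epsilon(s).\tag{15}$$

Second, let $\Lambda_T$ be the total $\lambda$-length of the arcs whose $\lambda$-length exceeds $T$. Condition on the data. By the transposition bound in Lemma 9, a given mixed arc forms a loop with probability at least $c/N$. A given $++$ arc and a given $--$ arc form a loop with probability at least $c/N^2$.

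So the loops with at most two arcs and $\lambda$-length greater than $T$ have expected total $\lambda$-length at least $ca\Lambda_T/N^2$. The complement of $\mathcal G$ contributes at most $t^2\lambda(\gamma)=o(1)$ to the unconditional expectation. Since $\lambda\le C\ell$, the claim and (13) give
$$\lim_{T\to\infty}\limsup_{t\to0}\mathbb E\Big[\frac aN\,t\Lambda_T\Big]=0.\tag{16}$$

**Step 5: comparison.** Put $Y=\sqrt{a/t}\,/N$ if no loop misses the gate, and $Y=0$ otherwise. Then $Y\le\sqrt{2/\epsilon}\,\sqrt{a/N}$. By Lemmas 8(1) and 9,
$$\mathbb P(\text{one loop})=e^{O(\epsilon)}\sqrt{\pi t}\;\mathbb EY+o(\sqrt t).\tag{17}$$

Given the data, the marks on the arcs are independent of the gluing. The number $M$ of marked arcs has conditional variance at most $N$. For $sT<1$, its conditional mean lies between
$$s(1-sT)(\lambda(\gamma)-\Lambda_T)\quad\text{and}\quad s\lambda(\gamma).$$
By (16), it follows that $\mathbb E\big[Y\,|1-\sqrt{tM/(sA)}|\big]\to0$ as $t\to0$ and then $s\to0$. In the same iterated limit, Lemmas 8(2) and 9 together with (15) give
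$$\mathbb P(E_s)/\sqrt s=e^{O(\epsilon)}\,2\sqrt A\;\mathbb EY+o(1).$$

Comparing with (14), we get $\mathbb EY=e^{O(\epsilon)}\rho(X)/(2\sqrt A)+o(1)$. Substitute this in (17) and let $\epsilon\to0$. This proves (11). ∎

Parts 1 and 2 together show that $\rho$ is bounded, so the integral in Theorem 1 is finite.

## 8. Proof of Theorem 1

We treat both counts together.

- For multicurves, let $\mathcal E_K$ be the set of filling multicurves with $i\le K$, and put $R_K=P(K)$ and $\omega=1$.
- For curves, let $\mathcal E_K$ be the set of non-simple curves with $i\le K$, and put $R_K=\frac12\sqrt{\pi t/A}\,P(K)$ and $\omega=\rho$. Simple curves contribute only finitely many types.

In both cases every fibre of $\Pi$ contains at most $CR_K$ elements of $\mathcal E_K$.

**Step 1: the local count.** Let $f$ be a continuous function with compact support in the filling currents. Sum $f(t\gamma)/R_K$ over $\gamma\in\mathcal E_K\cap\Pi^{-1}(\sigma)$. The result is uniformly bounded. By Proposition 6(2), it vanishes unless $t\sigma$ lies in a fixed compact set. By Propositions 6, 7 and 10, it tends to $f(\mathcal L_X)\omega(X)$ whenever $t\sigma\to F(X)$.

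Since $\Omega$ has full measure, summing over $\sigma$ and using (F1) gives
$$\frac{t^d}{R_K}\sum_{\gamma\in\mathcal E_K}f(t\gamma)\longrightarrow2^{3-2g}\int_{\mathcal T}f(\mathcal L_X)\,\omega(X)\,dX.\tag{18}$$

**Step 2: symmetries are negligible.** Only finitely many mapping classes fix a point of $\operatorname{supp}f$, and they have finite order. Let $\varphi\neq1$ be one of them. By Theorem 2 and Lemma 4, all but an exponentially negligible number of the $\varphi$-invariant terms in (18) have $t\gamma$ close to a $\varphi$-invariant Liouville current. For these terms, $\ell_Y(\gamma)\le1.1L$ for one of finitely many points $Y$ fixed by $\varphi$.

An invariant multicurve is a sum of $\langle\varphi\rangle$-orbits of curves. There are $O(e^{T/2})$ orbits of total length at most $T$. For orbits with at least two curves this follows from Huber's theorem, and for invariant curves it is [BP, Lemma 2.3]. The Euler product, as in Lemma 4, then gives $O(e^{0.6T})$ invariant multicurves of length at most $T$. For $T=1.1L$ this is negligible.

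So (18) descends to types: the measures
$$\frac{t^d}{R_K}\sum_{[\gamma]\in\mathcal E_K/\mathrm{Mod}}\delta_{[t\gamma]}\tag{19}$$
converge vaguely, on the space of filling currents modulo $\mathrm{Mod}$, to the measure $2^{3-2g}\omega\,dX$ on $\mathcal M_g$. It remains to show that no mass escapes.

**Step 3: short pants decompositions.** Every $\gamma\in\mathcal E_K$ has $\ell_Y(\gamma)\le C\sqrt K$ for some $Y\in\mathcal T$. For curves this is [AS, Thm. 1.2]; the following argument covers both cases. Build a neighbourhood of a minimal diagram from one unit Euclidean cross per double point. Extend its conformal structure to $S$ and uniformise. Average hyperbolic length over the parallel copies of $\gamma$. By Cauchy–Schwarz, the average is at most $C\sqrt{K\cdot2\pi|\chi|}$.

Bers' theorem and the collar lemma [Bu] now give a pants decomposition $\alpha_1,\dots,\alpha_{3g-3}$ with $\iota(\gamma,\alpha_j)\le C/t$ for all $j$. Fix $\epsilon>0$. If the systole of $Y$ is small enough in terms of $\epsilon$, we also have $\iota(\gamma,\alpha_1)\le\epsilon/t$. Call a type *thin* if it admits a pants decomposition satisfying both bounds.

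By Mumford compactness, every other type has a representative with $t\gamma$ in a fixed compact set $Q_\epsilon$. By Theorem 2 and Lemma 4, all but a negligible number of these lie near the Liouville currents in $Q_\epsilon$. They therefore lie in a compact set of filling currents.

**Step 4: there are few thin types.** Fix one of the finitely many types of pants decomposition, and a set $J$ of indices. Consider the types having a representative $\gamma$ with $\iota(\gamma,\alpha_j)\le M_j$ for all $j$, and with $\iota(\gamma,\alpha_j)=0$ exactly for $j\in J$. We take $M_j=0$ for $j\in J$. Choose such representatives for any finite collection of these types.

For $k\in\{1,\dots,n\}^{3g-3}$, form $\gamma_k$ by twisting $k_j$ times about $\alpha_j$ for $j\notin J$, and adding $k_j\alpha_j$ for $j\in J$. The resulting multicurves are all distinct and have $i\le K$.

Let $\alpha_j^*$ be the standard dual curve, which meets $\alpha_j$ at most twice and misses the other pants curves. By Proposition 6(2),
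$$\iota(\Pi\gamma_k,\alpha_j)\le M_j,\qquad\iota(\Pi\gamma_k,\alpha_j^*)\le2n(M_j+1)+O_\gamma(1).$$
In Dehn–Thurston coordinates, for large $n$, these bounds leave at most $Cn^{3g-3}\prod_j(M_j+1)^2$ possibilities for $\Pi\gamma_k$. Dividing by $n^{3g-3}$, the number of types is at most $C\prod_j(M_j+1)^2$ times the largest number of the $\gamma_k$ in one fibre.

If $J=\emptyset$, then $\gamma_k\in\mathcal E_K$. We get at most $C\epsilon^2t^{-d}R_K$ thin types, for small $t$. If $J\ne\emptyset$, we get at most $Ct^{2-d}P(K)=o(t^{-d}R_K)$ types.

Since $\epsilon$ is arbitrary, no mass escapes in (19). This proves the convergence in law, and it gives
$$\#(\mathcal E_K/\mathrm{Mod})\sim2^{3-2g}\,t^{-d}R_K\int_{\mathcal M_g}\omega\,dX.$$
Finally, (1) and $t=A/L$ give
$$2^{3-2g}t^{-d}P(K)\sim\frac{c_gL^{3g-3}e^L}{\sqrt{2\pi L}},\qquad\tfrac12\sqrt{\pi t/A}=\tfrac12\sqrt{\pi/L}.$$
Both formulas of Theorem 1 follow. ∎
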